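\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\title{Conformal maps for conformal loop ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Schramm, Sheffield and Wilson found the law of the conformal radius of the $k$th $\CLE_\kappa$ loop around a point. This radius is the first Taylor coefficient of the Riemann map onto the inside of the loop. We find the law of the whole map, for every $8/3<\kappa<8$ and every $k$. It is characterized by an explicit product formula in which any number of complex charges are placed in the disk; putting all of them at the origin gives back the law of the radius. As a consequence, every mixed moment of the Taylor coefficients is a finite and explicitly computable combination of moments of the radius. The proof goes through a Ward identity for $\CLE_\kappa$ that holds for simple and non-simple loops alike.
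\end{abstract}

\section{Introduction}

Fix $8/3<\kappa<8$ and consider a nested conformal loop ensemble $\CLE_\kappa$ in the unit disk $\D$, as constructed in \cite{She}. Number the loops that surround $0$ from the outside in. Let $A_k$ be the component containing $0$ of the complement of the $k$th loop, and let
\begin{equation}\label{fk}
f_k(z)=\rho\,(z+a_2z^2+a_3z^3+\cdots),\qquad \rho>0,
\end{equation}
be the conformal map from $\D$ onto $A_k$. Then $\rho$ is the \textbf{conformal radius} of $A_k$ seen from $0$. For $\kappa\le4$ the loop is $\partial A_k$, and for $\kappa>4$ it contains $\partial A_k$.

The first part of the following proposition comes from the conformal invariance and the nesting property of $\CLE_\kappa$ \cite{She,SW,MS}. The second part is the main theorem of Schramm, Sheffield and Wilson \cite{SSW}.

\begin{proposition}\label{p.known}
The law of $A_1$ is rotation invariant, and $f_k$ has the law of a composition of $k$ independent copies of $f_1$. Let $\alpha=(8-\kappa)(3\kappa-8)/(32\kappa)$. For $\Re s>-\alpha$,
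\[
\E[\rho^s]=M(s)^k,\qquad
M(s):=\frac{-\cos(4\pi/\kappa)}{\cos\bigl(\pi\sqrt{(1-4/\kappa)^2-8s/\kappa}\bigr)},
\]
and $\E[\rho^s]=\infty$ for real $s\le-\alpha$.
\end{proposition}

This formula has been extended in several directions. The joint law of the radius and the extremal distance from the loop to $\partial\D$ was found by Aru, Lupu and Sep\'ulveda \cite{ALS} for $\kappa=4$ and by Ang, Remy and Sun \cite{ARS} for $\kappa\le4$. For $\kappa>4$, Ang, Sun, Yu and Zhuang \cite{ASYZ} added the event that the loop touches $\partial\D$. Ang, Cai, Sun and Wu computed joint moments of three radii on the sphere \cite{ACSW1}, and the electrical thickness that was left open in \cite{SSW} (see \cite{ACSW2}). For two points in the disk, the bootstrap prediction of \cite{DJNRS} has recently been derived by Jin, Sun and Wu \cite{JSW} and by Cai, Jin, Sun and Wu \cite{CJSW}, using a formal spectral expansion and a formal inversion formula respectively.

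Each of these results concerns a few numbers attached to the loops. Our main result gives the law of the map $f_k$ itself. Put
\[
Q=\frac{\sqrt\kappa}2+\frac2{\sqrt\kappa}.
\]
For a univalent $f$ on $\D$ with $f'(0)>0$, and a complex measure $\sigma$ with compact support in $\D$, define
\begin{equation}\label{energy}
\cE_f(\sigma)=Q\int\log f'\,d\sigma-\iint\log\frac{f(z)-f(z')}{z-z'}\,\sigma(dz)\,\sigma(dz').
\end{equation}
The logarithms are the holomorphic branches that are real at the origin, and the quotient is $f'(z)$ when $z=z'$. Write $\tilde f(z)=\overline{f(\bar z)}$.

\begin{theorem}\label{t.main}
Let $8/3<\kappa<8$, $k\ge1$ and $f=f_k$. Let $\sigma,\tau$ be complex measures with compact support in $\D$, whose total masses $q,\tilde q$ satisfy
\[
q+\tilde q=Q,\qquad \Re\,(q-\tilde q)^2<\kappa/16 .
\]
Then
\begin{multline}\label{main}
\E\left[\rho^{-2}\exp\Bigl(\cE_f(\sigma)+\cE_{\tilde f}(\tau)-2\iint\log\bigl(1-f(z)\tilde f(\zeta)\bigr)\,\sigma(dz)\,\tau(d\zeta)\Bigr)\right]\\
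=\left(\frac{-\cos(4\pi/\kappa)}{\cos\bigl(2\pi(q-\tilde q)/\sqrt\kappa\bigr)}\right)^{k}
\exp\Bigl(-2\iint\log(1-z\zeta)\,\sigma(dz)\,\tau(d\zeta)\Bigr).
\end{multline}
\end{theorem}

For point charges $\sigma=\sum_i\sigma_i\delta_{z_i}$, all the factors are elementary. For instance,
\[
e^{\cE_f(\sigma)}=\prod_i f'(z_i)^{\sigma_i(Q-\sigma_i)}\prod_{i<j}\Bigl(\frac{f(z_i)-f(z_j)}{z_i-z_j}\Bigr)^{-2\sigma_i\sigma_j}.
\]
With $s=2q\tilde q-2$, the ratio of cosines in \eqref{main} is $M(s)$, and the inequality in the hypothesis says that $\Re s>-\alpha$. So the case $\sigma=q\delta_0$, $\tau=\tilde q\delta_0$ is the theorem of \cite{SSW}. The range of $q$ cannot be enlarged. Indeed, normalized univalent functions form a compact family, so the modulus of the integrand lies between two constant multiples of $\rho^{\Re s}$.

The formula contains all the information about $f_k$. Give $a_j$ the degree $j-1$.

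\begin{theorem}\label{t.moments}
Let $P$ and $\tilde P$ be monomials in $a_2,a_3,\dots$ of degrees $n$ and $\tilde n$, and let $\Re s>-\alpha$. If $n\ne\tilde n$, then $\E[\rho^sP(a)\tilde P(\bar a)]=0$. If $n=\tilde n$, then
\begin{equation}\label{moments}
\E[\rho^sP(a)\tilde P(\bar a)]=\sum_{j=0}^nR_j(s)\,M(s+2j)^k ,
\end{equation}
where the $R_j$ are rational functions that do not depend on $k$ and have no real poles in $(-\alpha,\infty)$. They are obtained from \eqref{main} by solving a finite triangular linear system. For example,
\begin{align}
\E\bigl[\rho^s|a_2|^2\bigr]&=\frac{M(s)^k-M(s+2)^k}{s+2},\label{ex1}\\
\E\bigl[\rho^s|a_3-a_2^2|^2\bigr]&=\frac{(2s+6)\bigl(M(s)^k-M(s+4)^k\bigr)}{(2s+6+3\kappa/4)(2s+6+12/\kappa)}.\label{ex2}
\end{align}
The law of $f_k$ is the only law on univalent maps $\D\to\D$ of the form \eqref{fk} that satisfies \eqref{main}.
\end{theorem}

In particular, since $M(0)=1$, each moment of the shape $f_k/\rho$ converges as $k\to\infty$ with error $O(M(2)^k)$. By \eqref{ex1} this rate is sharp.

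\medskip
The closest earlier work concerns the SLE loop measure on the sphere with $\kappa\le4$, which corresponds to the regime $k\to\infty$. Chavez and Pickrell \cite{CP} studied the moments of its Taylor coefficients when $\kappa=8/3$. Baverez and Jego \cite{BJ1} and Gordina, Qian and Wang \cite{GQW} derived an integration by parts formula from conformal restriction, and it is shown in \cite{BJ1} that this formula determines the measure. In \cite{BJ2}, Baverez and Jego showed that passing to the welding homeomorphism changes the central charge from $c$ to $26-c$ and produces a factor like our $\rho^{-2}$. We borrow both ideas, and Lemmas~\ref{l.span} and~\ref{l.div} are algebraic counterparts of steps in those papers. Ward identities for several simple loops appear in \cite{JSW}, and the duality between $c$ and $26-c$ is also central to \cite{CJSW}.

These restriction arguments are for simple loops. We obtain the integration by parts formula (Proposition~\ref{p.ward}) for all $8/3<\kappa<8$ in a different way, by turning the hypergeometric martingale of \cite{SSW} into a generating function for infinitely many martingales. The generating function is a Coulomb gas integral with one screening charge, in the sense of Dotsenko and Fateev \cite{DF}. That SLE martingales form Virasoro modules goes back to Bauer and Bernard \cite{BB} and Kyt\"ol\"a \cite{Kyt}. For other recent work on SLE martingales and exact formulas for CLE, see Miller and Werner \cite{MW}. We make no use of Liouville quantum gravity.

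\section{Operators and martingales}

\subsection{Reduction to formal power series}

We will need two values of the constant in \eqref{energy}, so we replace $Q$ there by an arbitrary $\beta\in\C$. Fix $q,\tilde q$ with $q+\tilde q=\beta$, and put
\[
h=q\tilde q,\qquad c(\beta)=1+6\beta^2 .
\]
We treat the moments $p_n=\int z^n\,d\sigma$ and $\tilde p_n=\int z^n\,d\tau$, $n\ge1$, as indeterminates of bidegrees $(n,0)$ and $(0,n)$, with $p_0=q$ and $\tilde p_0=\tilde q$. The degree is the sum of the two entries of the bidegree. A \textbf{coefficient} of a formal power series in these variables means the coefficient of a monomial. Let
\[
Z=\exp\Bigl(2\sum_{n\ge1}p_n\tilde p_n/n\Bigr)=\exp\Bigl(-2\iint\log(1-z\zeta)\,\sigma(dz)\,\tau(d\zeta)\Bigr).
\]

Let $\varphi=\varphi_1z+\varphi_2z^2+\cdots$ and $\tilde\varphi=\tilde\varphi_1z+\cdots$ be formal series with $r(\varphi):=\varphi_1\tilde\varphi_1\ne0$. In algebraic statements they are unrelated. For an actual conformal map, $\tilde\varphi(z)=\overline{\varphi(\bar z)}$ and $\log r(\varphi)$ is real. Define an operator on formal power series by
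\[
(U_\varphi H)(\sigma,\tau)=e^{\cE_\varphi(\sigma)+\cE_{\tilde\varphi}(\tau)}\,H(\varphi_*\sigma,\tilde\varphi_*\tau).
\]
Here all functions of $z$ are expanded and integrated term by term, so that $p_n$ is replaced by $\int\varphi^n\,d\sigma$. The constant term of the exponent is $h\log r(\varphi)$. The operator $U_\varphi$ does not lower degrees, and the chain rule gives
\begin{equation}\label{cocycle}
U_{\varphi\circ\psi}=U_\psi U_\varphi .
\end{equation}
The formal version of \eqref{main} is $\E[\rho^{-2}U_{f_k}Z]=M(2h-2)^kZ$, with $\beta=Q$.

The coefficients of $U_\varphi Z$ span a large space of functions. To state this, write $\varphi=\varphi_1\hat\varphi$ with $\hat\varphi=z+b_1z^2+b_2z^3+\cdots$, and likewise for $\tilde\varphi$. Give $b_j$ and $\tilde b_j$ the bidegrees $(j,0)$ and $(0,j)$.

\begin{lemma}\label{l.span}
Let $P(b,\tilde b)$ be a polynomial of bidegree $(n,\tilde n)$. For $0\le j\le\min(n,\tilde n)$ choose $q_j$ with $q_j(\beta-q_j)=h+j$. For all but finitely many $h$, the function $r(\varphi)^hP$ is a linear combination, over these $j$, of the coefficients of bidegree $(n-j,\tilde n-j)$ of $U_\varphi Z$ formed with $q=q_j$. The scalars are rational functions of the $q_j$.
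\end{lemma}

\begin{proof}
Write $r=r(\varphi)$. By \eqref{cocycle},
\begin{equation}\label{triang}
U_\varphi Z=r^h\,U_{\hat\varphi}\exp\Bigl(2\sum_{m\ge1}r^mp_m\tilde p_m/m\Bigr).
\end{equation}
By homogeneity, the coefficient of a monomial $p^I\tilde p^{\tilde I}$ of bidegree $(n,\tilde n)$ is therefore
\[
r^hP_I(b)\tilde P_{\tilde I}(\tilde b)+\sum_{j\ge1}r^{h+j}\times\bigl(\text{a polynomial of bidegree }(n-j,\tilde n-j)\bigr).
\]
Here $P_I$ is the coefficient of $p^I$ in $\exp\cE_{\hat\varphi}(\sigma)$, and $\tilde P_{\tilde I}$ is defined in the same way.

Let $\log(\hat\varphi(z)/z)=\sum\ell_jz^j$. Then $\cE_{\hat\varphi}(\sigma)$ equals $-2q\sum\ell_jp_j$ plus terms free of $q$. So $P_I$ is a polynomial in $q$ whose leading coefficient is a nonzero multiple of $\ell^I$. The monomials $\ell^I$ form a basis of the polynomials of degree $n$ in $b$, because $\ell_j-b_j$ depends only on $b_1,\dots,b_{j-1}$. Hence the $P_I$ form a basis for all but finitely many $q$. The same holds for the $\tilde P_{\tilde I}$, and the lemma follows by induction on $\min(n,\tilde n)$.
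\end{proof}

\subsection{Infinitesimal deformations}

For $n\ge1$ let $p_{-n}=-\frac n2\,\partial/\partial p_n$. For $n\in\Z$ define
\[
L_n=\beta(n+1)p_n-\sum_{j\in\Z}p_jp_{n-j},
\]
with derivatives placed on the right in each product. Define $\tilde L_n$ in the same way from $\tilde p$. The operator $L_n$ raises the degree by $n$. For a formal Laurent series $v=\sum v_nz^{n+1}$, put $L(v)=\sum v_nL_n$.

If $\eta$ is a power series with $\eta(0)=0$, then differentiating the definition of $U$ shows that $L(\eta)$ is the derivative of $U_\varphi$ at the identity in the direction $\delta\varphi=\eta$. Likewise $\tilde L(\eta)$ is the derivative in the direction $\delta\tilde\varphi=\eta$. Up to the relabeling $n\to-n$, the $L_n$ form the standard oscillator representation of the Virasoro algebra \cite{KR}, so that
\begin{equation}\label{vir}
[L(v),L(\eta)]=L(v\eta'-v'\eta)+\frac{c(\beta)}{12}\Res(v\eta''').
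\end{equation}
Residues are taken at $0$.

Set $J_0=(q-\tilde q)/2$, and set $J_n=p_n$ and $J_{-n}=-\tilde p_n$ for $n\ge1$. Since $p_{-n}Z=J_{-n}Z$ for $n\geq1$, and $p_0=J_0+\beta/2$, we have for every $n\in\Z$
\begin{equation}\label{LZ}
L_nZ=\Bigl(\beta nJ_n-\sum_{j\in\Z}J_jJ_{n-j}+\frac{\beta^2}4\,1_{n=0}\Bigr)Z=\tilde L_{-n}Z .
\end{equation}
The second equality holds because exchanging $\sigma$ and $\tau$ replaces $J_n$ by $-J_{-n}$.

We regard Laurent series as vector fields, and define $\varphi_*v$ by $(\varphi_*v)\circ\varphi=\varphi'v$. Write $v=v_-+v_+$, where $v_-$ collects the powers $z^j$ with $j\le0$. Call $v$ \textbf{polar} if $v=v_-$, and in that case put $v^*(z)=z^2v(1/z)$. By \eqref{LZ}, $L(v)Z=\tilde L(v^*)Z$.

For polar $v$, let $D^\varphi_v$ be the derivation, acting on functions of $(\varphi,\tilde\varphi)$, that is defined by
\begin{equation}\label{D}
D^\varphi_v\varphi=\varphi'v-w\circ\varphi,\qquad
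D^\varphi_v\tilde\varphi=w^*\circ\tilde\varphi-\tilde\varphi'v^*,\qquad\text{where } w=(\varphi_*v)_- .
\end{equation}
The first expression equals $(\varphi_*v)_+\circ\varphi$, so both are power series that vanish at $0$. Let $\cS\varphi=\varphi'''/\varphi'-\frac32(\varphi''/\varphi')^2$ be the Schwarzian derivative.

\begin{lemma}\label{l.alg}
For polar $v$,
\[
\bigl(L(v)-\tilde L(v^*)\bigr)U_\varphi Z=\Bigl(D_v^\varphi+\frac{c(\beta)}{12}\Res(v\,\cS\varphi)\Bigr)U_\varphi Z .
\]
\end{lemma}

\begin{proof}
We first check the usual transformation law
\begin{equation}\label{transf}
L(v)=U_\varphi L(\varphi_*v)U_\varphi^{-1}+\frac{c(\beta)}{12}\Res(v\,\cS\varphi).
\end{equation}
Join $\varphi$ to the identity by a path with $\partial_t\varphi=\eta\circ\varphi$, and put $u=\varphi_*v$. Along the path,
\[
\partial_tU_\varphi=U_\varphi L(\eta),\qquad \partial_tu=u\eta'-u'\eta,\qquad \partial_t\cS\varphi=(\eta'''\circ\varphi)\,\varphi'^2 .
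\]
By \eqref{vir}, the two terms on the right of \eqref{transf} have derivatives $\mp\frac{c(\beta)}{12}\Res(u\eta''')$. Their sum is thus constant, which proves \eqref{transf}.

Now $U_\varphi L(u)Z=U_\varphi\bigl(L(u_+)+\tilde L(w^*)\bigr)Z$. By \eqref{cocycle}, this is the derivative of $U_\varphi Z$ in the direction $(\delta\varphi,\delta\tilde\varphi)=(u_+\circ\varphi,\,w^*\circ\tilde\varphi)$. Similarly, $\tilde L(v^*)U_\varphi Z$ is the derivative in the direction $(0,\,\tilde\varphi'v^*)$. Subtracting gives the lemma.
\end{proof}

We next compare the derivations attached to a pair $(f,\tilde f)$ and to the inverse pair $(g,\tilde g)$. Differentiating $g\circ f=\mathrm{id}$ gives $\delta f=-f'\cdot(\delta g)\circ f$. It follows from \eqref{D} that, at any given pair, $D^g_w=D^f_v$ whenever $w=(f_*v)_-$, or equivalently $v=(g_*w)_-$. Thus, with $e_j=z^{-j}$,
\begin{equation}\label{DfDg}
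D^f_v=\sum_{j\ge0}w_j\,D^g_{e_j},\qquad\text{where }(f_*v)_-=\sum_{j\ge0}w_je_j .
\end{equation}
The sum is finite. For fixed $v$ the $w_j$ are functions of $f$, and we will need the resulting divergence.

\begin{lemma}\label{l.div}
For polar $v$,
\[
\sum_jD^g_{e_j}w_j=D^f_v\log r(f)+\frac{26}{12}\Res(v\,\cS f).
\]
\end{lemma}

\begin{proof}
Only finitely many Taylor coefficients are involved, so we may assume that $f$ converges near $0$. Put $u=f_*v$. For polar $e$ we have $D^g_ef=\eta_e\circ f$, where $\eta_e=-f_*\bigl((g_*e)_+\bigr)$. Hence $D^g_eu=u\eta_e'-u'\eta_e$.

The projection $e\mapsto e_+$ is given by a contour integral over $|y|>|z|$ with kernel $\frac1{y-z}-\frac1y$. Change variables by $g$ in this integral and subtract $e_+=0$. This gives $\eta_e(z)=-\Res_{y=0}K(z,y)e(y)$, where $K=K^0+K^1$ and
\[
K^0=\frac{g'(y)^2}{g'(z)\,(g(y)-g(z))}-\frac1{y-z},\qquad
K^1=\frac1y-\frac{g'(y)^2}{g'(z)\,g(y)} .
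\]
The function $yK$ is holomorphic near $(0,0)$. Writing $K=\sum_{j\ge0}K_j(z)y^{j-1}$, we get $\eta_{e_j}=-K_j$. Since $w_j=\Res(z^{j-1}u)$,
\begin{align*}
\sum_jD^g_{e_j}w_j&=-\Res\bigl(u\,\partial_1K(z,z)-u'\,K(z,z)\bigr)\\
&=-\Res\bigl(u\cdot(2\partial_1+\partial_2)K(z,z)\bigr).
\end{align*}
With $N=g''/g'$, Taylor expansion gives
\[
K^0(z,y)=\tfrac32N(z)+(y-z)\bigl(\tfrac14N^2+\tfrac56g'''/g'\bigr)(z)+O\bigl((y-z)^2\bigr).
\]
On the diagonal, therefore,
\[
(2\partial_1+\partial_2)K^0=3N'-\tfrac14N^2-\tfrac56g'''/g'=\tfrac{13}6\,\cS g,\qquad
(2\partial_1+\partial_2)K^1=\frac{g'^2}{g^2}-\frac1{z^2}.
\]
A change of variables shows that $\Res(u\,\cS g)=-\Res(v\,\cS f)$ and $\Res(ug'^2/g^2)=\Res(v/z^2)=0$. Finally, $\Res(u/z^2)=u_+'(0)=D^f_v\log r(f)$, because $D^f_v\tilde f=O(z^2)$.
\end{proof}

\subsection{Local martingales}

We use the construction of $\CLE_\kappa$ from radial $\SLE_\kappa(\kappa-6)$ in the following form. It is due to Sheffield \cite{She}; see also \cite{SW} for $\kappa\le4$ and \cite{MSW} for $\kappa>4$.

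\begin{proposition}\label{p.explore}
On a filtered probability space there are a Brownian motion $B$ and continuous adapted real processes $W,O$, started from $0$, with the following properties. Let $\theta=W-O$ and $T=\inf\{t:|\theta_t|=2\pi\}$.
\begin{enumerate}
\item On the subintervals of $[0,T)$ where $\theta\ne0$,
\[
dW_t=\sqrt\kappa\,dB_t+\frac{\kappa-6}2\cot(\theta_t/2)\,dt,\qquad dO_t=-\cot(\theta_t/2)\,dt .
\]
\item Up to time $T$, the process $|\theta|$ is the diffusion with generator $\frac\kappa2\partial_\theta^2+\frac{\kappa-4}2\cot(\theta/2)\partial_\theta$, reflected instantaneously at $0$. In particular, almost surely $T<\infty$ and the zero set of $\theta$ has Lebesgue measure zero.
\item Let $g_0=\mathrm{id}$ and $\partial_tg_t=g_t\,(e^{iW_t}+g_t)/(e^{iW_t}-g_t)$. Then $g_T^{-1}$ has the law of $f_1$.
\end{enumerate}
\end{proposition}

For the rest of this section we take
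\begin{equation}\label{params}
\mu=\frac i{\sqrt\kappa},\qquad \beta=-2\mu-\frac1{2\mu},\qquad \gamma=1-\frac4\kappa,\qquad \nu=2\mu(q-\tilde q).
\end{equation}
Then $\beta^2=4-Q^2$. So $c:=c(\beta)$ is the central charge of $\CLE_\kappa$, and $c(Q)=26-c$.

The Loewner equation gives $\partial_tU_{g_t}=U_{g_t}\cL_{W_t}$, where
\[
\cL_x=L_0+\tilde L_0+2\sum_{n\ge1}\bigl(e^{-inx}L_n+e^{inx}\tilde L_n\bigr).
\]
By It\^o's formula, while $\theta_t\neq0$ the drift of $U_{g_t}H(W_t,O_t)$ is $U_{g_t}(\cG H)(W_t,O_t)$, where
\[
\cG=\frac\kappa2\partial_x^2+\frac{\kappa-6}2\cot\frac{x-y}2\,\partial_x-\cot\frac{x-y}2\,\partial_y+\cL_x .
\]

We build a solution of $\cG H=0$ from the functions used in \cite{SSW}, namely
\[
G_\nu(\theta)={}_2F_1\bigl(\gamma+\nu,\gamma-\nu;\gamma+\tfrac12;\sin^2(\theta/4)\bigr).
\]
Each $G_\nu$ is even and analytic on $(-2\pi,2\pi)$, with $G_\nu(0)=1$. Since $|\gamma|<1/2$, Gauss's formula shows that it extends continuously to the endpoints, with $G_\nu(\pm2\pi)=\cos\pi\nu/\cos\pi\gamma$. Let
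\[
V(u)=2\sum_{n\ge1}\frac{p_ne^{-inu}+\tilde p_ne^{inu}}n,\qquad e^{-2\mu V(u)}=\sum_{j\in\Z}\Lambda_je^{iju},
\]
and define, for $|x-y|\le2\pi$,
\begin{equation}\label{H}
H(x,y)=Z\,e^{\mu V(x)+\mu V(y)}\sum_{j\in\Z}\Lambda_j\,e^{ij(x+y)/2}\,G_{\nu+j}(x-y).
\end{equation}
Only finitely many $j$ contribute in each degree. Every coefficient of $H$ is bounded and continuous.

\begin{lemma}\label{l.H}
The following hold coefficient by coefficient.
\begin{enumerate}
\item $H(x,y)=Z+O((x-y)^2)$, uniformly in $x$.
\item $H(x,y)=Z\cos\pi\nu/\cos\pi\gamma$ when $|x-y|=2\pi$.
\item $\cG H=0$ when $0<|x-y|<2\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $H$ is symmetric in $x$ and $y$, smooth near the diagonal, periodic along it, and equal to $Z$ on it. This gives the first claim. When $|x-y|=2\pi$, we have $e^{ij(x+y)/2}=(-1)^je^{ijy}$ and $G_{\nu+j}(2\pi)=(-1)^jG_\nu(2\pi)$. This gives the second.

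For the third claim, analyticity in $x-y$ lets us assume that $y<x$. Keep $q$ fixed and let $\mu$ be a complex parameter, with $\kappa=-1/\mu^2$, $\tilde q=\beta-q$, and the other quantities as in \eqref{params}. Each coefficient of $\cG H$ is holomorphic in $\mu$ on the connected set where $\mu\ne0$ and $\gamma=1+4\mu^2$ has real part greater than $-1/2$. So it suffices to treat $\Re\gamma>3$.

In that range the Mehler--Dirichlet formula \cite[14.3.1 and 14.12.1]{DLMF}, combined with Euler's transformation, reads
\[
G_\nu(x-y)=C\int_y^xe^{i\nu(u-(x+y)/2)+\Omega}\,du .
\]
Here $C$ depends only on $\gamma$, and
\[
\Omega=\Bigl(\frac8\kappa-1\Bigr)\log\sin\frac{x-y}2-\frac4\kappa\Bigl(\log\sin\frac{x-u}2+\log\sin\frac{u-y}2\Bigr).
\]
Put $\chi(u)=V(u)+i(\tilde q-q)u$. Then
\[
H=C\int_y^x\Phi\,du,\qquad \Phi=Z\exp\bigl(\Omega+\mu\chi(x)+\mu\chi(y)-2\mu\chi(u)\bigr).
\]
Write $\xi_y=\cot\frac{y-x}2$, $\xi_u=\cot\frac{u-x}2$ and $\xi=\cot\frac{u-y}2$. Since $\Re\gamma>3$, we may differentiate under the integral without boundary terms, and $\xi_u\Phi$ vanishes at both endpoints. It is therefore enough to prove that
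\begin{equation}\label{exact}
\cG\Phi+\partial_u(\xi_u\Phi)=0 .
\end{equation}

Let $J(u)=\chi'(u)=-2i\sum_{n\in\Z}J_ne^{-inu}$, and abbreviate $J=J(x)$ and $J'=J'(x)$. By \eqref{LZ},
\[
\cL_xZ=2\sum_{n\in\Z}e^{-inx}L_nZ=\bigl(\tfrac12J^2-\beta J'+\tfrac12\beta^2\bigr)Z .
\]
The operator $\cL_x$ is the sum of a multiplication operator and the derivation $\delta$ given by
\[
\delta p_n=np_n+2n\sum_{m\ge1}e^{-imx}p_{n+m},\qquad
\delta\tilde p_n=n\tilde p_n+2n\sum_{m\ge1}e^{imx}\tilde p_{n+m}.
\]
Summing a finite geometric series gives
\[
\delta\chi(u)=\xi_u\,\bigl(J-J(u)\bigr)-2\sum_{m\ge1}\bigl(p_me^{-imx}+\tilde p_me^{imx}\bigr).
\]
At $u=x$ the first term becomes $-2J'$. The last sum does not depend on $u$, so it cancels in $\delta\bigl(\chi(x)+\chi(y)-2\chi(u)\bigr)$. Hence the left side of \eqref{exact}, divided by $\Phi$, equals
\begin{align*}
&\tfrac12J^2-\beta J'+\tfrac12\beta^2-2\mu J'+\mu\xi_y\bigl(J-J(y)\bigr)-2\mu\xi_u\bigl(J-J(u)\bigr)\\
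&\quad+\tfrac\kappa2\bigl((\Omega_x+\mu J)^2+\Omega_{xx}+\mu J'\bigr)-\tfrac{\kappa-6}2\,\xi_y(\Omega_x+\mu J)\\
&\quad+\xi_y\bigl(\Omega_y+\mu J(y)\bigr)+\xi_u\bigl(\Omega_u-2\mu J(u)\bigr)+\partial_u\xi_u ,
\end{align*}
where
\[
\kappa\Omega_x=2\xi_u+\tfrac{\kappa-8}2\xi_y,\qquad
\kappa\Omega_y=2\xi-\tfrac{\kappa-8}2\xi_y,\qquad
\kappa\Omega_u=-2\xi_u-2\xi .
\]
The terms in $J(y)$ and $J(u)$ cancel directly. Those in $J^2$ cancel because $\kappa\mu^2=-1$, those in $J'$ because $\beta=\kappa\mu/2-2\mu$, and those in $J$ by the formula for $\Omega_x$. In what remains, substitute
\[
\partial_x\xi_y=\tfrac12(1+\xi_y^2),\qquad \partial_x\xi_u=-\partial_u\xi_u=\tfrac12(1+\xi_u^2),\qquad \xi(\xi_y-\xi_u)=1+\xi_y\xi_u .
\]
The coefficients of $\xi_y^2$, $\xi_u^2$ and $\xi_y\xi_u$ vanish, and the constant term is $\beta^2/2+\kappa/8-1+2/\kappa=0$. This proves \eqref{exact}.
\end{proof}

\subsection{Passing through $\theta=0$}

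It\^o's formula says nothing about the times at which $\theta=0$, and for $\kappa\le4$ the drift of $W$ is not integrable there. The quadratic bound in Lemma~\ref{l.H} lets us discard these times.

\begin{lemma}\label{l.stop}
With the parameters \eqref{params}, the identity
\[
\frac{\cos\pi\nu}{\cos\pi\gamma}\;\E\bigl[U_{g_T}Z\bigr]=Z
\]
holds in every degree $n\le-2\Re h$.
\end{lemma}

\begin{proof}
We have $g_t(z)=F_t^{-1}(e^tz)$, where $F_t$ is univalent on $\D$ with $F_t(0)=0$ and $F_t'(0)=1$. Each Taylor coefficient of $F_t^{-1}$ is bounded by a universal constant. By \eqref{cocycle}, the matrix entries of $U_{g_t}$ with output degree $n$ are $O(e^{(2\Re h+n)t})$, and so they are bounded.

Fix a monomial of degree $n$. Let $X_t$ be its coefficient in $U_{g_t}H(W_t,O_t)$, and $Y_t$ its coefficient in $U_{g_t}Z$. Then $X$ is bounded and continuous on $[0,T]$, and $Y$ is Lipschitz with a deterministic constant. By Lemma~\ref{l.H}, $|X_t-Y_t|\le C\theta_t^2$.

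Fix $t_0\ge1$ and a small $\epsilon>0$, and let $\bar T=\min(T,t_0)$. Put $S_0=0$ and
\[
S_j'=\inf\{t\ge S_j:|\theta_t|=\epsilon\},\qquad S_{j+1}=\inf\{t\ge S_j':\theta_t=0\}.
\]
By continuity, only finitely many of these times precede $\bar T$. Between $S_j'\wedge\bar T$ and $S_{j+1}\wedge\bar T$, the process $X$ is a bounded local martingale by Lemma~\ref{l.H}, so its increment has mean zero. On the other intervals we compare $X$ with $Y$. With $\Delta_j=(S_j'-S_j)\wedge1$, this gives
\begin{equation}\label{err}
\bigl|\E X_{\bar T}-X_0\bigr|\le C\sum_j\E\bigl[(t_0\Delta_j+\epsilon^2)\,1_{S_j<\bar T}\bigr].
\end{equation}

By \cite[Lemma~3]{SSW} with $\lambda=-1$, the process $e^{-t}G_{\nu_0}(\theta_t)$, stopped at $T$, is a martingale when $\nu_0^2=\gamma^2-8/\kappa$. Since $G_{\nu_0}(\epsilon)=1+\epsilon^2/(2\kappa(\gamma+\frac12))+O(\epsilon^4)$, we get
\[
\E\Delta_0\ge1-\E e^{-S_0'}=1-1/G_{\nu_0}(\epsilon)\ge\epsilon^2/C .
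\]
By the strong Markov property of $|\theta|$, the same bound holds for $\Delta_j$ given $S_j<\bar T$. So the right side of \eqref{err} is at most a constant, depending on $t_0$, times
\[
\E\sum_j\Delta_j1_{S_j<\bar T}\le\E\,\mathrm{Leb}\bigl\{t\le T\wedge(t_0+1):|\theta_t|\le\epsilon\bigr\}.
\]
This tends to $0$ with $\epsilon$, by Proposition~\ref{p.explore}. Thus $\E X_{\bar T}=X_0$. Now let $t_0\to\infty$ and use the first two parts of Lemma~\ref{l.H}.
\end{proof}

\subsection{The Ward identity}

Let $f$ be $f_1$ precomposed with an independent uniform rotation. Put $g=f^{-1}$ and $r=r(f)=\rho^2$. Let $\cP$ be the algebra of polynomials in $1/f'(0)$, $1/\tilde f'(0)$ and the Taylor coefficients of $f$ and $\tilde f$. The pair $(g,\tilde g)$ generates the same algebra in this way. For each $P\in\cP$, the random variable $r^sP$ is bounded when $\Re s$ is large.

\begin{proposition}\label{p.ward}
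Let $8/3<\kappa<8$, let $w$ be polar and let $P\in\cP$. For all $s$ with sufficiently large real part,
\[
\E\Bigl[\Bigl(D^g_w+\frac c{12}\Res(w\,\cS g)\Bigr)(r^sP)\Bigr]=0 .
\]
\end{proposition}

\begin{proof}
The rotations $(g,\tilde g)\mapsto(\lambda g,\lambda^{-1}\tilde g)$, $|\lambda|=1$, preserve the law of $g$. By \eqref{D} they commute with the operator in the statement. Averaging over $\lambda$, we may assume that $P$ is invariant. Then $P$ is a linear combination of integer powers of $r$ times polynomials in the variables $b,\tilde b$ of Lemma~\ref{l.span}, taken for $\varphi=g$.

Note that $r(g)=1/r$. By Lemma~\ref{l.span}, for all but finitely many $s$ the function $r^sP$ is a linear combination of coefficients of series $U_gZ$. Their degrees are bounded, and their weights $h$ have $h+s$ bounded, uniformly in $s$.

By Lemma~\ref{l.alg}, our operator sends each such coefficient to the corresponding coefficient of $(L(w)-\tilde L(w^*))U_gZ$. The latter is a finite linear combination of coefficients of $U_gZ$, again of bounded degree. The series $U_gZ$ is unchanged by the rotations above, so it has the law of $U_{g_T}Z$. When $\Re s$ is large, Lemma~\ref{l.stop} therefore shows that $\E[U_gZ]$ agrees with a constant multiple of $Z$ in all the degrees involved. (The constant term in that lemma shows that $\cos\pi\nu\neq0$.) Since $(L(w)-\tilde L(w^*))Z=0$, the expectation vanishes. The excluded values of $s$ follow by continuity.
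\end{proof}

\section{Proofs of main results}

From now on $\beta=Q$. The constant $c$ and the random maps $f,g$ are as in Proposition~\ref{p.ward}.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\mathcal Q$ be the connected open set of $q$ for which $\Re\,(q-\tilde q)^2<\kappa/16$. It contains points with $\Re h$ arbitrarily large. Each coefficient of $r^{-1}U_fZ$ is $r^{h-1}$ times a polynomial in $q$ with bounded random coefficients. By Proposition~\ref{p.known}, the series
\[
\Theta=\E\bigl[r^{-1}U_fZ\bigr]
\]
is well defined and has coefficients holomorphic on $\mathcal Q$. Its constant term is $M(2h-2)$. Because of the uniform rotation in $f$, it has only components of bidegree $(n,n)$.

Fix a polar $v$ and a coefficient $\Xi$ of $U_fZ$, and let $w_j$ be as in \eqref{DfDg}. For large $\Re h$, apply Proposition~\ref{p.ward} with $w=e_j$ to the function $r^{-1}w_j\Xi$, and sum over $j$. Since $\cS g$ is a power series,
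\[
\sum_jw_j\Res(e_j\,\cS g)=\Res\bigl((f_*v)\,\cS g\bigr)=-\Res(v\,\cS f).
\]
Using \eqref{DfDg} and then Lemma~\ref{l.div}, we obtain
\begin{align*}
0&=\E\Bigl[r^{-1}\Bigl(D^f_v+\sum_j\bigl(D^g_{e_j}w_j\bigr)-\bigl(D^f_v\log r\bigr)-\frac c{12}\Res(v\,\cS f)\Bigr)\Xi\Bigr]\\
&=\E\Bigl[r^{-1}\Bigl(D^f_v+\frac{26-c}{12}\Res(v\,\cS f)\Bigr)\Xi\Bigr].
\end{align*}
As $26-c=c(Q)$, Lemma~\ref{l.alg} identifies the last line with a coefficient of $(L(v)-\tilde L(v^*))\Theta$. By analytic continuation, for every $q\in\mathcal Q$,
\begin{equation}\label{ishi}
L_{-m}\Theta=\tilde L_m\Theta\qquad(m\ge1).
\end{equation}

By \eqref{LZ}, the series $\Theta-M(2h-2)Z$ also satisfies \eqref{ishi}, and it has no constant term. Suppose that it is nonzero, and let its lowest component have bidegree $(n,n)$. The part of \eqref{ishi} of bidegree $(n-m,n)$ shows that this component is killed by $L_{-m}$ for $1\le m\le n$. Now $L_{-m}$ equals $qm\,\partial/\partial p_m$ plus terms free of $q$, and the derivatives $\partial/\partial p_1,\dots,\partial/\partial p_n$ have no common kernel in bidegree $(n,n)$. So $L_{-1},\dots,L_{-n}$ have a common kernel there for only finitely many $q$. Hence $\Theta=M(2h-2)Z$ outside a countable set of $q$, and by continuity on all of $\mathcal Q$.

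The series $U_fZ$ is unchanged when $f$ is postcomposed with a rotation, and the law of $f_1$ is invariant under conjugation by rotations. So we may replace $f$ by $f_1$ in the definition of $\Theta$. Proposition~\ref{p.known} and \eqref{cocycle} then give
\begin{equation}\label{formal}
\E\bigl[\rho^{-2}U_{f_k}Z\bigr]=M(2h-2)^kZ .
\end{equation}

It remains to pass to actual measures. Suppose that $\sigma$ and $\tau$ are supported in $\{|z|\le R\}$ with $0<R<1$. Replace them by their images under $z\mapsto tz$, where $|t|<1/R$. The integrand in \eqref{main} is then holomorphic in $t$. By compactness of the normalized univalent functions and the Schwarz lemma, it is $O(\rho^{2\Re h-2})$, locally uniformly in $t$. Thus both sides of \eqref{main} are holomorphic in $t$, and by \eqref{formal} they have the same Taylor series at $t=0$. Take $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.moments}]
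Apply Lemma~\ref{l.span} with $\varphi=f_k$ and $h=1+s/2$, so that $b_j=a_{j+1}$ and $r(\varphi)=\rho^2$. Multiply by $\rho^{-2}$ and take expectations using \eqref{formal}. For all but finitely many $s$ with $\Re s>-\alpha$, the moment becomes a combination of the numbers $M(s+2j)^k$ times coefficients of $Z$ of bidegree $(n-j,\tilde n-j)$. These coefficients vanish if $n\ne\tilde n$. If $n=\tilde n$ we get \eqref{moments}, with each $R_j$ a rational function of $q_0,\dots,q_n$ that does not involve $k$.

For real $s>-\alpha$ the numbers $M(s+2j)$ are distinct and positive. So the equations \eqref{moments} for $k=1,\dots,n+1$ form an invertible Vandermonde system for the $R_j$. It follows that $R_j$ is regular at such $s$, and that it is unchanged when any $q_i$ is replaced by the other root $Q-q_i$. Hence $R_j$ is rational in $s$. At the excluded values of $s$, the statements hold by continuity.

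For the examples, put $S=a_3-a_2^2$ and $\hat f=f_k/\rho$. Up to degree two,
\[
\cE_{\hat f}(\sigma)=2\tilde qa_2\,p_1+\bigl((Q+2\tilde q)S+\tilde qa_2^2\bigr)p_2-Sp_1^2,\qquad \int\hat f\,d\sigma=p_1+a_2p_2 .
\]
By \eqref{triang}, the coefficient of $p_1\tilde p_1$ in \eqref{formal} reads
\[
\E\bigl[\rho^s(4h|a_2|^2+2\rho^2)\bigr]=2M(s)^k,
\]
which is \eqref{ex1}.

Next let $\ell$ be the linear functional that takes $2\tilde q$ times the coefficient of $p_2$ minus the coefficient of $p_1^2$. Define $\tilde\ell$ symmetrically. In the variables $p$ alone,
\[
\ell(U_{\hat f}1)=(1+2Q\tilde q+4\tilde q^2)S,\quad \ell(U_{\hat f}\,p_1)=0,\quad \ell(U_{\hat f}\,p_2)=2\tilde q,\quad \ell(U_{\hat f}\,p_1^2)=-1 .
\]
The component of $Z$ of bidegree $(2,2)$ is $p_2\tilde p_2+2p_1^2\tilde p_1^2$. Applying $\ell\otimes\tilde\ell$ to \eqref{formal} therefore gives
\[
\E\bigl[\rho^s\bigl(d\,|S|^2+(4h+2)\rho^4\bigr)\bigr]=(4h+2)M(s)^k,
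\]
where
\[
d=(1+2Qq+4q^2)(1+2Q\tilde q+4\tilde q^2)=(4h+2+3\kappa/4)(4h+2+12/\kappa).
\]
This is \eqref{ex2}.

Finally, suppose that another law satisfies \eqref{main}. Expand in $t$ as in the previous proof. Since any finite number of the moments $p_n,\tilde p_n$ can be prescribed freely, this law satisfies \eqref{formal}. By the argument above, it has the same moments $\E[\rho^sP(a)\tilde P(\bar a)]$ as $f_k$ for all $s\ge0$. The variables $\rho,a_2,a_3,\dots$ are each bounded, so these moments determine their joint law.
\end{proof}

\section{Open problems}

Our results describe the nested domains around a single point. They do not give the joint law of conformal radii at several points that are surrounded by different loops. For two points in the disk, \cite{DJNRS,JSW,CJSW} give a formula in terms of conformal blocks. Equation \eqref{formal} proves the diagonalization of the nesting step that underlies such formulas, for all $8/3<\kappa<8$, but we have not justified the inversion of the conformal block transform. For three or more points in the disk we know of no rigorous formula for general $\kappa$.

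When $\kappa>4$, the map $f_k$ sees only one complementary component of the loop. It would be interesting to have an analogue of \eqref{main} that also involves the outer boundary of the loop, or several of its components.

\begin{thebibliography}{DJNRS}
\bibitem[ACSW1]{ACSW1} M. Ang, G. Cai, X. Sun and B. Wu. Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond. arXiv:2107.01788.
\bibitem[ACSW2]{ACSW2} M. Ang, G. Cai, X. Sun and B. Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.
\bibitem[ALS]{ALS} J. Aru, T. Lupu and A. Sep\'ulveda. Extremal distance and conformal radius of a $\CLE_4$ loop. \emph{Ann. Probab.} 50, 2022.
\bibitem[ARS]{ARS} M. Ang, G. Remy and X. Sun. The moduli of annuli in random conformal geometry. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 58, 2025.
\bibitem[ASYZ]{ASYZ} M. Ang, X. Sun, P. Yu and Z. Zhuang. Boundary touching probability and nested-path exponent for non-simple CLE. arXiv:2401.15904.
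\bibitem[BB]{BB} M. Bauer and D. Bernard. SLE martingales and the Virasoro algebra. \emph{Phys. Lett. B} 557, 2003.
\bibitem[BJ1]{BJ1} G. Baverez and A. Jego. The CFT of SLE loop measures and the Kontsevich--Suhov conjecture. arXiv:2407.09080.
\bibitem[BJ2]{BJ2} G. Baverez and A. Jego. Conformal welding and the matter--Liouville--ghost factorisation. arXiv:2502.17076.
\bibitem[CJSW]{CJSW} G. Cai, S. Jin, X. Sun and B. Wu. Correlation functions of 2D critical models via a KPZ relation for conformal blocks. arXiv:2611.32485.
\bibitem[CP]{CP} A. Chavez and D. Pickrell. Werner's measure on self-avoiding loops and welding. \emph{SIGMA} 10, 2014.
\bibitem[DF]{DF} Vl. S. Dotsenko and V. A. Fateev. Conformal algebra and multipoint correlation functions in 2D statistical models. \emph{Nuclear Phys. B} 240, 1984.
\bibitem[DJNRS]{DJNRS} M. Downing, J. L. Jacobsen, R. Nivesvivat, S. Ribault and H. Saleur. Reflecting boundary conditions in critical loop models. arXiv:2512.10400.
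\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 14.
\bibitem[GQW]{GQW} M. Gordina, W. Qian and Y. Wang. Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra. \emph{J. Math. Pures Appl.}, 2025.
\bibitem[JSW]{JSW} S. Jin, X. Sun and B. Wu. Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT. arXiv:2611.27767.
\bibitem[KR]{KR} V. G. Kac and A. K. Raina. \emph{Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}. World Scientific, 1987.
\bibitem[Kyt]{Kyt} K. Kyt\"ol\"a. Virasoro module structure of local martingales of SLE variants. \emph{Rev. Math. Phys.} 19, 2007.
\bibitem[MS]{MS} J. Miller and S. Sheffield. Imaginary geometry III: reversibility of $\SLE_\kappa$ for $\kappa\in(4,8)$. \emph{Ann. of Math.} 184, 2016.
\bibitem[MSW]{MSW} J. Miller, N. Sun and D. B. Wilson. The Hausdorff dimension of the CLE gasket. \emph{Ann. Probab.} 42, 2014.
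\bibitem[MW]{MW} J. Miller and W. Werner. On the direct SLE-martingale approach to the integrability of conformal loop ensembles. arXiv:2610.31648.
\bibitem[She]{She} S. Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.
\bibitem[SSW]{SSW} O. Schramm, S. Sheffield and D. B. Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288, 2009.
\bibitem[SW]{SW} S. Sheffield and W. Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176, 2012.
\end{thebibliography}

\end{document}
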